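# Donaldson Invariants and Compact Simple Lie Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson's polynomial invariants of smooth four-manifolds have been defined for the structure groups $SU(2)$ and $SO(3)$ and, by Kronheimer, for $SU(N)$ and $PU(N)$. We construct them for every compact simple Lie group $G$, every principal $G$-bundle, and every closed oriented four-manifold with $b^+>1$.

For each $G$, we prove that the invariants vanish on connected sums whose summands both have $b^+>0$, and that they are nonzero for the K3 surface. We also compute the blowup formula through order $2h$, where $h$ is the dual Coxeter number. Its first nontrivial coefficient is the degree of the adjoint variety of $G$.

Reducible instantons cannot be avoided for a general group. We show that their normal index grows linearly with the charge, which gives intersection numbers in a stable range. The blowup formula then extends the definition to all charges.

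**Contents.** 1. Introduction · 2. An overview of the article · 3. Moduli spaces of $G$-instantons · 4. Invariants in the stable range · 5. Blowups and connected sums · 6. The K3 surface · Appendix A. Products of partially defined classes

## 1 Introduction

The polynomial invariants of a smooth four-manifold $X$ were introduced by Donaldson [Don] as intersection numbers on moduli spaces of $SU(2)$ instantons. They vanish when $X$ splits as a connected sum of two manifolds with $b^+>0$, but not when $X$ is an algebraic surface. They therefore distinguish smooth structures on a fixed topological manifold.

The instanton equation makes sense for any compact structure group, and Donaldson anticipated a corresponding theory of invariants, including a vanishing theorem (see the account in [Bal, §1]). Mariño and Moore [MM, §1.1] ask whether the resulting function is a diffeomorphism invariant for compact simple groups of higher rank. They give a physical argument that it is, and identify the singularities of the moduli space as the obstacle to a mathematical definition.

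Kronheimer [Kr] gave such a definition for $SU(N)$ and $PU(N)$, and Daemi and Xie [DX] developed it further. The construction rests on a feature of type $A$: if $c_1$ is coprime to $N$, a generic metric admits no reducible instantons. For a group such as $E_8$, every bundle of large charge carries reducible instantons for every metric. Over projective surfaces, Balaji [Bal] constructed an algebraic compactification of the moduli space for arbitrary simple groups. To our knowledge, invariants of smooth four-manifolds have not been constructed outside type $A$.

Our first theorem provides them. Below, $\mathbb A_G(X)$ is a space of polynomials in symbols $f[a]$, where $f\in H^*(BG;\mathbb Q)$ and $a\in H_*(X;\mathbb Q)$; see Definition 2.2. We write $q\in H^4(BG;\mathbb Q)$ for the class which measures the charge.

**Theorem 1.** *Let $G$ be a compact connected Lie group with simple Lie algebra. Let $P$ be a principal $G$-bundle over a closed, connected, oriented smooth four-manifold $X$ with $b^+(X)>1$, and fix an orientation of its determinant line. Intersection numbers on moduli spaces of $G$-instantons define a linear map*
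$$D_{X,P}:\mathbb A_G(X)\to\mathbb Q$$
*which is independent of the metric and all other auxiliary choices, and is natural under orientation-preserving diffeomorphisms.*

There is no hypothesis on $\pi_1(X)$, on $\pi_1(G)$, or on the characteristic classes of $P$.

### Properties of the invariants

Let $h$ be the dual Coxeter number of $G$. The *adjoint variety* is the orbit of the highest root line in $\mathbb P(\mathfrak g_{\mathbb C})$, and we write $c_G$ for its degree. For instance,
$$c_{SU(N)}=\binom{2N-2}{N-1},\qquad c_{Sp(n)}=2^{2n-1},\qquad c_{G_2}=18.$$
Let $Q_j\to\overline{\mathbb{CP}}^2$ be the bundle of charge $j$ which is trivial away from a point, and let $E$ be the exceptional class of $\widehat X=X\#\overline{\mathbb{CP}}^2$.

**Theorem 2.** *With the orientations of Convention 5.6, every $z\in\mathbb A_G(X)$ satisfies $D_{\widehat X,P\#Q_0}(z)=D_{X,P}(z)$ and*
$$D_{\widehat X,P\#Q_1}\big(z\,q[E]^j\big)=\begin{cases}0,&0<j<2h,\\ c_G\,D_{X,P}(z),&j=2h.\end{cases}$$

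For $SU(2)$ this is, up to sign convention, the formula of Friedman and Morgan [FM], which Fintushel and Stern [FS] extended to all orders. Higher rank blowup formulas appear in [MM], and in [NY] for moduli of sheaves.

**Theorem 3.** *If $X=X_1\#X_2$ with $b^+(X_1),b^+(X_2)>0$, then $D_{X,P}=0$ for all $G$ and $P$.*

**Theorem 4.** *Let $X$ be a quartic K3 surface with hyperplane class $H$, and let $P$ be the $G$-bundle of charge $k$ which is trivial away from a point. For all sufficiently large $k$,*
$$D_{X,P}\big(q[H]^{2hk-2\dim G}\big)\ne0.$$

It follows that for every $G$ the invariants distinguish the homeomorphic manifolds $K3\#\overline{\mathbb{CP}}^2$ and $3\mathbb{CP}^2\#20\overline{\mathbb{CP}}^2$.

### Future directions

Our construction uses rational coefficients throughout.

**Problem 1.1.** Determine which denominators occur in $D_{X,P}$.

When $G$ is not simply laced, Definition 2.2 excludes certain products of high degree classes on loops and surfaces, because bubbles at an intersection point may contribute to them.

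**Problem 1.2.** Describe these contributions, and extend $D_{X,P}$ to the excluded products.

**Problem 1.3.** Extend Theorem 4 to all projective surfaces with $p_g>0$, and prove the relation to Seiberg–Witten invariants predicted in [MM].

## 2 An overview of the article

Throughout, $G$ is as in Theorem 1, with center $Z$ and Lie algebra $\mathfrak g$. Cohomology has rational coefficients, and the dimension of a metrizable space is its covering dimension.

### Bundles and charge

Normalize the invariant inner product on $\mathfrak g$ so that the coroots of long roots have square length $2$. On a Cartan subalgebra we then have
$$\sum_{\alpha}\alpha(x)\alpha(y)=2h\,(x,y),\tag{2.1}$$
where the sum runs over all roots. Define $q\in H^4(BG)$ by $-2p_1(\operatorname{ad}P)=4h\,q(P)$. The *charge* of $P$ is $k=\langle q(P),[X]\rangle$.

The bundles isomorphic to $P$ away from a finite set are classified by their charges $\kappa\in k+\mathbb Z$, and we denote them by $P_\kappa$. The expected dimension of the moduli space on $P_\kappa$ is [AHS]
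$$N(\kappa)=4h\kappa-(1-b_1+b^+)\dim G.$$

### Observables

Consider the free graded-commutative algebra on the sum of the spaces $H^{2d}(BG)\otimes H_j(X)$ with $d\ge2$ and $0\le j\le2$. We write $f[a]$ for $f\otimes a$ and give it degree $2d-j$.

**Definition 2.2.** A monomial $z=f_1[a_1]\cdots f_r[a_r]$, with $f_i\in H^{2d_i}(BG)$, is *admissible* if

1. $d_i\le2h-2$ for all $i$, and
2. $d_i+d_l\le2h$ whenever $i\neq l$ and both $a_i$ and $a_l$ have positive dimension.

The span of the admissible monomials is $\mathbb A_G(X)$. The factors of degree two, which have the form $q[\Sigma]$ with $\Sigma\in H_2(X)$, are called *divisorial*. We write $m(z)$ for the total degree of the other factors.

The generators of $H^*(BG)$ have $d$ at most the Coxeter number, which is at most $2h-2$. Thus for every $G$, all monomials in the basic point classes and the classes $q[\Sigma]$ are admissible. These are the observables considered in [MM]. If $G$ is simply laced, the Coxeter number is $h$, and every monomial formed from the generators is admissible. Multiplication by a divisorial factor always preserves admissibility.

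### The stable range

Set $C_X=(1+b^+)\dim G+1$. Lemma 3.6 provides a constant $\varepsilon\in(0,1]$ which depends only on $G$. We say that $(k,z)$ is in the *stable range* if
$$\varepsilon k\ \ge\ m(z)+C_X+4.\tag{2.3}$$
Replacing $(X,P,z)$ by $(\widehat X,P\#Q_1,z\,q[E]^{2h})$ raises $k$ by one and does not change the right side. Finitely many such replacements bring any triple into the stable range.

### Organization and strategy

Section 3 studies the moduli spaces, using a variant of Kronheimer's holonomy perturbations [Kr, §3]. We make each locus of reducibles smooth, but do not try to remove the obstructions normal to it. What we use instead is a lower bound on its normal index. For $SU(2)$, perturbations which leave the abelian equation unchanged, and the device of raising normal indices by an invertible modification, occur in work of Daemi and Miller Eismeier [DME].

Section 4 defines the invariants in the stable range. Each observable gives a cohomology class on an open subset of the compactified moduli space, and the divisorial classes extend across the reducibles. Appendix A explains how to multiply such classes.

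Section 5 proves Theorem 2 in the stable range. Since $c_G\neq0$, we can then extend the definition to all charges, as is done for $SU(2)$ in [FM]. Theorem 3 is proved in the same section and Theorem 4 in Section 6. These last two proofs adapt the dimension count and the positivity argument of [Don].

## 3 Moduli spaces of $G$-instantons

Fix $p>4$. Connections are of class $L^p_1$, hence continuous, and are taken modulo all $L^p_2$ bundle automorphisms. Norms on $\operatorname{ad}P$ use the multiple of the Killing form for which
$$\|F_A^-\|^2_{L^2}-\|F_A^+\|^2_{L^2}=4h\kappa\quad\text{on }P_\kappa.$$
The stabilizer $\Gamma_A$ is the centralizer of the holonomy of $A$, and its Lie algebra consists of the parallel sections of $\operatorname{ad}P$. We call $A$ *irreducible* if $\Gamma_A=Z$, and *reducible* otherwise. A reducible connection may have finite stabilizer.

### 3.1 Perturbations

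Choose the following data:

- a closed ball $U\subset X$ and a smooth 2-form $\omega$ supported in its interior;
- smooth maps $\gamma_1,\dots,\gamma_s:[0,1]\times U\to X$ with $\gamma_i(0,b)=\gamma_i(1,b)=b$, such that every $\gamma_i(t,\cdot)$ is a local diffeomorphism;
- a smooth conjugation-equivariant map $\varphi:G^s\to\mathfrak g$.

Every smooth loop belongs to such a family. For each $x\in X$, the set of $b$ whose loops pass through $x$ has measure zero. Let $\eta_i(b)$ be the holonomy of $A$ around $\gamma_i(\cdot,b)$.

**Definition 3.1.** The *elementary perturbation* associated to these data is
$$V(A)=\omega\otimes(\operatorname{Ad}\eta_1-1)\,\varphi(\eta_1,\dots,\eta_s).$$
It is a smooth gauge-equivariant map from $C^0$ connections to $C^0$ forms, and each of its derivatives is bounded independently of $A$. It *avoids* $x_0\in X$ if the maps $\gamma_i$ do.

A *perturbation* is a series $\pi=\sum V_\alpha$ of elementary ones such that $\sum_\alpha\sup\|D^jV_\alpha\|<\infty$ for all $j\geq0$ and $\sum_\alpha\sup_A\|V_\alpha(A)\|_{L^2}<1$. An *instanton* is a solution of
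$$(F_A+\pi(A))^+=0.$$
We write $M_\kappa$ for the moduli space of instantons on $P_\kappa$, and $M^*_\kappa$ for its irreducible part.

The factor $\operatorname{Ad}\eta_1-1$ ensures that
$$\langle\pi(A),\xi\rangle=0\quad\text{for every $A$-parallel section }\xi.\tag{3.2}$$

Call a metric *generic* if no nonzero rational class in $H^2(X)$ has an anti-self-dual harmonic representative. Generic metrics are dense if $b^+>0$, and any two are joined by a path of generic metrics if $b^+>1$ [DK, §4.3].

**Lemma 3.3.** *If the metric is generic, $A$ is an instanton, and $\xi$ is $A$-parallel, then $\langle F_A,\xi\rangle=0$.*

*Proof.* The Lie algebra of $\Gamma_A$ is spanned by generators of circle subgroups, so we may assume that $\xi$ is one. Then $A$ reduces to the centralizer $L$ of $\xi$, and a nonzero multiple of $\langle\,\cdot\,,\xi\rangle$ is the derivative of a character of $L$. So $\langle F_A,\xi\rangle$ is closed and represents a real multiple of an integral class. It is anti-self-dual by (3.2), and therefore vanishes. ∎

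### 3.2 Regularity along the reducible loci

Fix a generic metric and an instanton $A$ with stabilizer $\Gamma$. There are parallel orthogonal splittings
$$\operatorname{ad}P=\mathfrak h\oplus\mathfrak m,\qquad\mathfrak h=\mathfrak z\oplus\mathfrak h',$$
where $\mathfrak h$ is the subbundle fixed by $\Gamma$, and $\mathfrak z$ is the trivial bundle spanned by the parallel sections of $\mathfrak h$. The fibers of $\mathfrak h$ are subalgebras, and they are proper exactly when $A$ is reducible. Both $F_A$ and $\pi(A)$ take values in $\mathfrak h$.

Consider a nearby connection whose stabilizer has the same dimension and number of components as $\Gamma$. By the slice theorem, it is gauge equivalent to $A+a$ for a unique small $a$ in
$$\mathcal S_A=\{a\in L^p_1(\Lambda^1\otimes\mathfrak h):d_A^*a=0\}.$$
By (3.2) and Lemma 3.3, the $\mathfrak z$-component of the equation at $A+a$ is $d^+a_{\mathfrak z}$. Thus on $\mathcal S_A$ the equation takes values in
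$$\mathcal E_A=(\operatorname{im}d^+\otimes\mathfrak z)\oplus L^p(\Lambda^+\otimes\mathfrak h'),$$
which has codimension $b^+\operatorname{rk}\mathfrak z$ in $L^p(\Lambda^+\otimes\mathfrak h)$.

**Definition 3.4.** The pair $(g,\pi)$ is *regular* if $g$ is generic and the linearized equation $\mathcal S_A\to\mathcal E_A$ is surjective at every instanton on every $P_\kappa$. Regularity of a path is defined in the same way, allowing the parameter to vary in the linearization.

**Proposition 3.5.** *Let $g$ be generic and $x_0\in X$. Any perturbation can be made regular by adding an arbitrarily small perturbation whose terms avoid $x_0$. If $b^+>1$, any two regular pairs are joined by a regular path.*

*Proof.* Choose a countable dense family of elementary perturbations avoiding $x_0$. Their linear combinations, with rapidly increasing weights in an $\ell^1$ norm, form a separable Banach space $\mathcal P$. We claim that for any instanton $A$, the forms $\pi'(A)^+$ with $\pi'\in\mathcal P$ are dense in $L^p(\Lambda^+\otimes\mathfrak h')$.

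Let $x\ne x_0$. Closed subgroups of $G$ satisfy the descending chain condition. Hence there are finitely many loops at $x$, avoiding $x_0$, whose holonomies $\eta_1,\dots,\eta_s$ have common centralizer $\Gamma$. Any vector in $\mathfrak h_x$ is then the value at $(\eta_1,\dots,\eta_s)$ of an equivariant map $\varphi$. A vector in $\mathfrak h_x$ orthogonal to all the spaces $(\operatorname{Ad}\eta_i-1)\mathfrak h_x$ is fixed by every $\eta_i$, so it lies in $\mathfrak z_x$. Therefore
$$\sum_i(\operatorname{Ad}\eta_i-1)\mathfrak h_x=\mathfrak h'_x.$$
The sections $(\operatorname{Ad}\eta_i-1)\varphi(\eta)$ thus span $\mathfrak h'$ near $x$. Since $\omega$ is arbitrary, the claim follows.

The linearized equation has closed image of finite codimension in $\mathcal E_A$, and its $\mathfrak z$-component is onto. By the claim, the equation is a submersion as a map $\mathcal P\times\mathcal S_A\to\mathcal E_A$ near the given solution. Its zero set projects to $\mathcal P$ by a smooth Fredholm map, whose regular points are the regular solutions. Countably many such charts cover all solutions with a given charge, stabilizer dimension and number of stabilizer components. The first assertion now follows from the Sard–Smale theorem.

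For the second, choose a path of generic metrics and a path of perturbations with the given endpoints. Apply the same argument, multiplying the elementary perturbations by functions of the parameter which vanish at the endpoints. ∎

### 3.3 The normal index

The main estimate comes from the simplicity of $\mathfrak g$.

**Lemma 3.6.** *There is $\varepsilon\in(0,1]$ such that every proper subalgebra $\mathfrak h\subset\mathfrak g$, with orthogonal complement $\mathfrak m$, satisfies*
$$-\operatorname{tr}_{\mathfrak m}(\operatorname{ad}\xi)^2\ \ge\ -\frac{\varepsilon}{4h}\operatorname{tr}_{\mathfrak g}(\operatorname{ad}\xi)^2\qquad\text{for all }\xi\in\mathfrak h.$$

*Proof.* The kernel of the action of $\mathfrak h$ on $\mathfrak m$ is an ideal of $\mathfrak h$ which commutes with $\mathfrak m$. It is therefore a proper ideal of $\mathfrak g$, hence zero. So the left side is positive when $\xi\ne0$. The set of pairs $(\mathfrak h,\xi)$ with $|\xi|=1$ is compact. ∎

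**Proposition 3.7.** *For a regular pair, $M^*_\kappa$ is a manifold of dimension $N(\kappa)$, and $M_\kappa\setminus M_\kappa^*$ is a countable union of manifolds of dimension at most*
$$N(\kappa)-\varepsilon\kappa+C_X.$$
*For a regular path, the same holds with all dimensions increased by one.*

*Proof.* Write $\operatorname{ind}\mathfrak h$ and $\operatorname{ind}\mathfrak m$ for the indices of $d_A^*\oplus d_A^+$ on the two summands. Their sum is $N(\kappa)$. The derivative of $\pi$ is a compact operator from $L^p_1$ to $L^p$, so the solutions near $A$ in $\mathcal S_A$ form a manifold of dimension
$$\operatorname{ind}\mathfrak h+(1+b^+)\operatorname{rk}\mathfrak z.$$
If $A$ is irreducible, this is $N(\kappa)$.

Suppose that $A$ is reducible. The equation gives $\|F_A^+\|_{L^2}<1$. By the Chern–Weil formula and Lemma 3.6,
$$-2p_1(\mathfrak m)\ \ge\ \frac{\varepsilon}{4h}\|F_A^-\|_{L^2}^2-\|F_A^+\|_{L^2}^2\ \ge\ \varepsilon\kappa-1.$$
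The index theorem now gives
$$\operatorname{ind}\mathfrak m=-2p_1(\mathfrak m)-(1-b_1+b^+)\operatorname{rk}\mathfrak m\ \ge\ \varepsilon\kappa-1-(1+b^+)\operatorname{rk}\mathfrak m.$$
The bound follows because $\operatorname{rk}\mathfrak m+\operatorname{rk}\mathfrak z\le\dim G$. ∎

### 3.4 Compactness

An *ideal instanton* of charge $\kappa$ is a point $a=(A,\mathbf x)$ of
$$\overline M_\kappa=\bigsqcup_{\ell\ge0}M_{\kappa-\ell}\times\operatorname{Sym}^\ell X.$$
We call $A$ its *background* and the points of $\mathbf x$ its *bubbles*. The union is finite, because every instanton has charge greater than $-1/(4h)$.

Let $\nu_a$ be the charge density of $A$ plus the point masses at $\mathbf x$. We say that $a_n\to a$ if $\nu_{a_n}\to\nu_a$ weakly and, up to bundle isomorphisms, the backgrounds converge in $L^p_1$ on compact subsets of $X\setminus\mathbf x$.

Let $\mathbf P$ be the set of isomorphism classes of triples $(a,x,\sigma)$, where $x$ is not a bubble of $a$ and $\sigma$ is a point of the background bundle over $x$. It carries the corresponding notion of convergence, and $G$ acts on it with stabilizers $\Gamma_A$.

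**Proposition 3.8.** *These notions of convergence make $\overline M_\kappa$ a compact metrizable space and $\mathbf P$ a metrizable $G$-space. The ideal instantons with reducible background form a closed set. The same holds for a path of metrics and perturbations.*

*Proof.* Sequential compactness is proved as in [Kr, §3.2], and we recall the steps. The equation bounds $F^+$ in $L^\infty$, and hence bounds the energy. By Uhlenbeck's gauge fixing theorem [Uh1] and elliptic estimates, a subsequence converges weakly in $L^p_1$, and so uniformly, on compact sets away from finitely many points. The holonomies $\eta_i(b)$ converge for almost every $b$. By dominated convergence, the perturbation terms converge in $L^p$. The limit therefore solves the equation, and the local convergence is strong.

A finite energy Sobolev connection on a punctured four-ball extends over the puncture in class $L^2_1$ after a change of gauge [Uh2]. In Coulomb gauge the extension is $L^p_1$, because $F^+$ is bounded. Finally, $|F^+|^2$ cannot concentrate, so the charge lost at a point of energy concentration is a positive integer.

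For metrizability, consider the functions
$$a\mapsto\int_X\chi\,d\nu_a,\qquad a\mapsto\int_U\chi(b)\,\psi(\eta_1(b),\dots,\eta_s(b))\,db,$$
where $\chi$ and $\psi$ are continuous and $\psi$ is conjugation-invariant. They are continuous by dominated convergence. Countably many of them separate points, since a connection is determined by its holonomy. Together with sequential compactness, this identifies $\overline M_\kappa$ with a compact subset of $\mathbb R^{\mathbb N}$.

For $\mathbf P$, adjoin the coordinate $x$ and the analogous integrals with $\psi$ arbitrary. In these, the holonomies are transported from $b$ to $x$ along short geodesics and read in the frame $\sigma$.

Since $G/Z$ has no small subgroups, a reducible connection has a parallel automorphism at a definite distance from $Z$. Along a convergent sequence, a subsequence of these automorphisms converges to a noncentral parallel automorphism of the limit. ∎

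By the slice theorem for compact group actions [Br1, Ch. II], $\mathbf P$ is a principal $G/Z$-bundle over the set of pairs $(a,x)$ with irreducible background.

### 3.5 Orientations

For any connected $G$, the real determinant line of $d_A^*\oplus d_A^+$ is orientable over the space of connections modulo the full gauge group [JTU, Theorem 4.6(b)]. That space is connected, so there are two orientations. We fix one and suppress it from the notation. It orients $M_k^*$ for every regular pair, compatibly with regular paths.

## 4 Invariants in the stable range

Fix a regular pair and an admissible monomial $z=f_1[C_1]\cdots f_r[C_r]$, where the $C_i$ are connected oriented submanifolds in general position. Thus their only intersections are transverse double points of two surfaces. Write $e_i=2d_i-\dim C_i$ for the degree of the $i$th factor.

### 4.1 Cohomology classes

Let $\Sigma\subset X$ be a connected oriented surface with a spin structure. Over the space of connections on $\Sigma$, let $\mathcal L_\Sigma$ be the dual determinant line of the Dirac operator coupled to $\operatorname{ad}P\otimes\mathbb C$. It has a canonical gauge-equivariant section $s_\Sigma$, which is nonzero exactly where the operator is invertible. As in [DK, §5.2], the families index theorem gives
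$$c_1(\mathcal L_\Sigma)=2h\cdot q(\mathbf P)/[\Sigma]\quad\text{on }M^*_\kappa.$$

**Lemma 4.1.** *There is an integer $n_G>0$ such that $\mathcal L_\Sigma^{n_G}$ descends to a line bundle on the set of all ideal instantons with no bubble on $\Sigma$.*

*Proof.* The stabilizer $\Gamma_A$ acts on the fiber by a character. Decomposing the complexified adjoint bundle into eigenbundles of a parallel section $\xi$, we see that the derivative of this character at $\xi$ is a multiple of $\int_\Sigma\langle F_A,\xi\rangle$. This vanishes by Lemma 3.3, so the character factors through $\pi_0\Gamma_A$.

In a faithful representation of $G$, the centralizer of a subset depends only on its linear span. Every $\Gamma_A$ is therefore a stabilizer for the conjugation action on one fixed compact manifold $G^s$. There are finitely many such groups up to conjugacy. Take $n_G$ divisible by their numbers of components.

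Now fix $y\in\Sigma$. On the part of $\mathbf P$ over $y$ with no bubble on $\Sigma$, the line bundle $\mathcal L_\Sigma^{n_G}$ is $G$-equivariant, and all stabilizers act trivially on its fibers. It therefore descends to the orbit space. ∎

**Construction 4.2.** To each factor of $z$ we assign a closed set $B_i\subset\overline M_\kappa$ and a class $u_i\in H^{e_i}(\overline M_\kappa\setminus B_i)$.

- For a divisorial factor $q[C_i]$, the set $B_i$ consists of the ideal instantons with a bubble on $C_i$, and $u_i=c_1(\mathcal L_{C_i}^{n_G})/(2hn_G)$.
- For any other factor, $B_i$ consists of those with a bubble on $C_i$ or with reducible background, and $u_i=f_i(\mathbf P)/[C_i]$. Here we use $H^*(BG)=H^*(B(G/Z))$.

This makes $\overline M_\kappa$ a *marked space* in the sense of Appendix A. The *weight* of a point $a$ is the sum of the $e_i$ with $a\in B_i$. The *size* of a closed set is, roughly, the largest value of dimension plus weight on it.

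### 4.2 The dimension count

Write $S_\kappa=\overline M_\kappa\setminus M_\kappa^*$. This is a countable union of *pieces*. On each piece, the background varies in one of the manifolds of Proposition 3.7, and the bubbles have fixed multiplicities and fixed incidences with the $C_i$.

**Proposition 4.3.** *If $(\kappa,z)$ is in the stable range, the dimension and weight of each piece add up to at most $N(\kappa)-4$. Hence $\operatorname{size}(S_\kappa)\le N(\kappa)-4$ and $\operatorname{size}(\overline M_\kappa)\le N(\kappa)$.*

No relation between $\deg z$ and $N(\kappa)$ is assumed here.

*Proof.* For each bubble point, add the dimension of the locus on which it moves to the degrees $e_i$ of the cycles through it. The result is

- $4$, if it lies on no cycle;
- $2d_i$, if it lies on $C_i$ alone;
- $2d_i+2d_l-4$, if it lies on $C_i\cap C_l$.

By admissibility, each of these is at most $4h-4$. Also $N(\kappa-\ell)=N(\kappa)-4h\ell$. A piece with $\ell\ge1$ bubbles and irreducible background therefore gives at most $N(\kappa)-4\ell$.

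A reducible background adds at most $m(z)$ to the weight. By Proposition 3.7, such a piece gives at most
$$N(\kappa)-4\ell-\varepsilon(\kappa-\ell)+C_X+m(z)\ \le\ N(\kappa)-\varepsilon\kappa+C_X+m(z)\ \le\ N(\kappa)-4.\qquad∎$$

**Definition 4.4.** If $(k,z)$ is in the stable range and $\deg z=N(k)$, we set
$$D_{X,P}(z)=\langle u_1\cdots u_r,\overline M_k\rangle,$$
using the pairing of Definition A.3. If $\deg z\ne N(k)$, we set $D_{X,P}(z)=0$.

**Proposition 4.5.** *If $b^+>1$, this number is independent of the regular pair. It depends only on the classes $f_i$ and $[C_i]$, multilinearly and graded-symmetrically.*

*Proof.* Join two regular pairs by a regular path. Construction 4.2 applies to the parametrized compactification, because every metric on the path is generic. The complement of its top stratum has size at most $N(k)-3$. Lemma A.4(iii) gives independence of the pair.

Linearity in $f_i$ and graded symmetry are immediate. Any two systems of cycles can be compared with a third in general position with both, so it remains to vary one cycle at a time. Suppose $\sum_t\lambda_t[C_1^t]=0$ in $H_j(X)$, where each $C^t_1$ is in general position with $C_2,\dots,C_r$. We must show that the corresponding combination of pairings vanishes.

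If the first factor is divisorial, enlarge $B_1$ to all of $S_k$. The size of $S_k$ is still at most $N(k)-2$, so the pairings are unchanged by Lemma A.4(i). They now depend only on the classes $q(\mathbf P)/[C_1^t]$ on $M^*_k$, and these satisfy the given relation.

Otherwise, choose a smooth rational chain bounding $\sum\lambda_tC_1^t$, transverse to the other cycles and their intersections. Let $W$ be its support. Enlarge $B_1$ to the set of ideal instantons with reducible background or with a bubble on $W$. On the complement, $\sum\lambda_tf_1(\mathbf P)/[C^t_1]=0$.

It remains to check the size. Since $\dim W\le3$, the set $W$ misses the other zero-dimensional cycles and the double points. It meets $C_l$ only if $j>0$ and $\dim C_l>0$. A bubble on $W$ therefore contributes at most $2d_1+1$ or $2d_1+2d_l-3$, and both are at most $4h-3$. The proof of Proposition 4.3, with $3\ell$ in place of $4\ell$, gives size at most $N(k)-3$. So Lemma A.4(i) applies again. ∎

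**Remark 4.6.** The proof shows that the pairing depends on a divisorial class $u_i$ only through its restriction to $M_k^*$.

**Remark 4.7.** For $G=SU(2)$ and $X$ simply connected, one may take $\pi=0$ and a metric given by the Freed–Uhlenbeck theorem [DK, §4.3]. Lemma A.4(ii), applied to Donaldson's divisors, then identifies Definition 4.4 with his polynomial invariant.

## 5 Blowups and connected sums

### 5.1 Stretching the neck

Let $X$ and $Y$ be four-manifolds with points $x_0,y_0$, metrics $g,g'$, and perturbations $\pi,\pi'$ whose terms avoid these points. Assume that $(g,\pi)$ is regular, and that the $L^2$ sums in Definition 3.1 are less than $1/2$ for both perturbations. Every $G$-bundle on $X\#Y$ is a connected sum. Fix one, of charge $\widehat k$.

A *degenerating sequence* on $X\#Y$ is chosen in three steps.

1. Take finite partial sums of $\pi$ and $\pi'$, of length tending to infinity with $n$.
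2. Form the conformal connected sum as in [DK, §7.2], with neck size tending to zero, and so small that these partial sums avoid the neck.
3. Replace the resulting pair by a regular pair $(g_n,\pi_n)$, with error tending to zero as fast as we wish.

Write $\overline M(n)$ for the compactified moduli space of $(g_n,\pi_n)$.

The proof of Proposition 3.8 shows that any sequence $a_n\in\overline M(n)$ has a subsequence converging on $X\setminus x_0$ and on $Y\setminus y_0$ to ideal instantons. Let $k_X$ and $k_Y$ be their charges, counting no bubbles at $x_0$ or $y_0$. Since $|F^+|^2$ does not concentrate in the neck,
$$k_X+k_Y\le\widehat k.\tag{5.1}$$

Regard $\overline M_\kappa(X)$ as a subset of $\overline M_{\kappa+1}(X)$ by adding a bubble at $x_0$. Choose a charge $\kappa^+\ge\widehat k+1$ on $X$, and form
$$\mathcal M=\overline M_{\kappa^+}(X)\ \sqcup\ \bigsqcup_n\overline M(n).$$
A sequence with $n\to\infty$ converges in $\mathcal M$ if it converges on $X\setminus x_0$.

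The space $\mathcal M$ is compact and metrizable. To see this, use the functions in the proof of Proposition 3.8 which avoid $x_0$, together with $1/n$ and functions supported on a single $\overline M(n)$. The rest of that proposition and Lemma 4.1 hold with the same proofs. Hence a monomial $z$ on $X$, with cycles avoiding $x_0$, makes $\mathcal M$ a marked space. On each fiber this is the marking of Construction 4.2.

Lemma A.2 now gives the following.

**Lemma 5.2.** *Let $S\subset\overline M_{\kappa^+}(X)$ be closed, with $\operatorname{size}(S)<\deg z$. Then the product class of $z$ on $\mathcal M$ has a lift $\widetilde z$ supported on a closed set $V\subset\mathcal M$ disjoint from $S$.*

### 5.2 Instantons on $\overline{\mathbb{CP}}^2$

Let $Y=\overline{\mathbb{CP}}^2$, with the Fubini–Study metric and $\pi'=0$. This metric is anti-self-dual with positive scalar curvature, so $d_A^+$ is surjective for every instanton $A$ [AHS]. The moduli space $\widetilde M$ of instantons on $Q_1$, framed at $y_0$, is therefore a smooth $G$-manifold of dimension $4h$. The determinant line orients it up to an overall sign.

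Choose lines $E_1,\dots,E_j$ avoiding $y_0$, no three concurrent. Write $\mathcal L_i$ and $s_i$ for their determinant lines and canonical sections. We say that an ideal instanton *jumps* if, for each $i$, either $s_i$ vanishes on its background or it has a bubble on $E_i$. This is a closed condition.

**Lemma 5.3.** *If $j\ge1$, no ideal instanton on $Y$ of charge zero jumps. If $j=2h$, a jumping ideal instanton of charge one has no bubbles.*

*Proof.* A background of charge zero is trivial, and $s_i$ is nonzero at the trivial connection on a sphere. In that case every $E_i$ must contain a bubble. A single bubble lies on at most two lines, and $2h\ge4$. ∎

Take $j=2h$. By the lemma, the section $s=(s_1,\dots,s_{2h})$ has compact zero set in $\widetilde M$. It defines a compactly supported Euler class $e(s)$ of top degree.

**Proposition 5.4.** *We have $\int_{\widetilde M}e(s)=\pm(2h)^{2h}c_G$.*

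*Proof.* Since $s$ is equivariant, $e(s)$ lifts to a compactly supported equivariant class for a maximal torus $T$. We apply the localization formula [AB].

A fixed point of $T$ is an instanton with holonomy in $T$. Its flux through a line is an element $\lambda$ of the coroot lattice, which determines it, and its charge is $(\lambda,\lambda)/2$. The fixed points thus correspond to the coroots $\lambda=\theta^\vee$ of the long roots $\theta$.

At such a point, the root line bundle of $\alpha$ has degree $\alpha(\lambda)$. The real index of $d_A^*\oplus d_A^+$ on it is $2\alpha(\lambda)^2-2$, and the framing adds $2$. The Cartan summand contributes nothing. The tangent space is therefore
$$\bigoplus_{\alpha(\lambda)>0}\mathbb C_\alpha^{\oplus\alpha(\lambda)^2}=\mathbb C_\theta^{\oplus4}\oplus\bigoplus_{\alpha(\theta^\vee)=1}\mathbb C_\alpha.$$
By dimension, the last sum has $2h-4$ terms. The normalizer of $T$ permutes the fixed points transitively. It respects these descriptions, and it preserves the orientation of $\widetilde M$ because $G$ is connected. So the orientation of $\widetilde M$ differs from the displayed complex orientations by a single overall sign.

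By (2.1), the weight of $\mathcal L_i$ is $\pm\sum_\alpha\alpha(\lambda)\alpha=\pm2h\,\theta$. Hence
$$\int_{\widetilde M}e(s)=\pm(2h)^{2h}\sum_{\theta\text{ long}}\frac{\theta^{2h}}{\theta^4\prod_{\alpha(\theta^\vee)=1}\alpha}=\pm(2h)^{2h}\sum_{\theta\text{ long}}\frac{\theta^{2h-3}}{\prod_{\alpha(\theta^\vee)>0}\alpha}.$$

The adjoint variety has complex dimension $2h-3$, and its $T$-fixed points are the long root lines. At the line of $\theta$, the bundle $\mathcal O(1)$ has weight $-\theta$, and the tangent weights are the $-\alpha$ with $\alpha(\theta^\vee)>0$. The last sum is thus the localization formula for the degree $c_G$. ∎

### 5.3 The blowup formula

Consider the bundle $P\#Q_1$, where $P$ has charge $k$. Let $R\subset M_k^*(X)$ and $R'\subset\widetilde M$ be compact submanifolds of codimension zero, with $R'$ invariant under $G$. The space of gluing data is the fiber bundle
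$$O=\mathbf P|_{R\times\{x_0\}}\times_GR'\longrightarrow R.$$

We use the gluing theorem of [DK, Theorems 7.2.62 and 7.2.63], which holds for any compact structure group, in its unobstructed case. It applies to instantons $A$ on $X$ and $A'$ on $Y$ with surjective linearized equations. For a small neck, it identifies the instantons close to $A$ and $A'$ away from the neck, of the same total charge, with isomorphism classes of triples. A triple consists of a nearby instanton on each side and an identification of the fibers over $x_0$ and $y_0$.

**Proposition 5.5.** *The degenerating sequence can be chosen so that the following holds for all $R$ and $R'$. For large $n$, gluing defines a codimension zero embedding $\Phi_n$ of $O$ in the top stratum of $\overline M(n)$, and:*

1. *the glued connections converge to the given ones on compact subsets of $X\setminus x_0$ and $Y\setminus y_0$, uniformly on $O$;*
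2. *if $a_n\in\overline M(n)$ converges on the two sides to interior points of $R$ and $R'/G$, then $a_n\in\Phi_n(\operatorname{int}O)$ for large $n$.*

*Proof.* First suppose that $\pi$ is a finite sum and that step 3 is omitted. The linearized equations are surjective along $R$ and $R'$. The term $\pi(A)$ is supported away from the neck and depends only on the restriction of $A$ away from the neck. So the construction of approximate solutions and of right inverses in [DK, §7.2] is unchanged.

Since the maps $\gamma_i(t,\cdot)$ are local diffeomorphisms, integration along the loops is bounded on every $L^r$. Thus $D\pi_A$ is bounded on $L^r$, and
$$\|\pi(A+a)-\pi(A+a')-D\pi_A(a-a')\|_{L^r}\le C\big(\|a\|_{L^{2r}}+\|a'\|_{L^{2r}}\big)\|a-a'\|_{L^{2r}}.$$
This is the estimate used there for the term $(a\wedge a)^+$. The existence and uniqueness arguments therefore apply, uniformly over the compact set $O$, and give the proposition in this case.

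In general, exhaust $M^*_k(X)$ and $\widetilde M$ by sets $R_n$ and $R'_n$. A compact set of transversely cut out solutions persists under small changes of the equation, with uniqueness nearby. At stage $n$, take the partial sum so long that $R_n$ persists. Then take the neck so small that the preceding case applies to $(R_i,R'_i)$ for all $i\le n$. Finally, take the error in step 3 so small that the glued solutions persist. ∎

Gluing identifies the determinant line on $P\#Q_1$ with the product of the determinant line on $P$ and the framed determinant line on $Q_1$ [DK, §7.1–7.2]. The same discussion applies to $Q_0$, with a single point in place of $\widetilde M$.

**Convention 5.6.** Orient $\widetilde M$ so that the sign in Proposition 5.4 is positive, and orient the single point positively. Orient the determinant lines on $P\#Q_0$ and $P\#Q_1$ so that gluing preserves orientations.

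**Proposition 5.7.** *Theorem 2 holds when $(k,z)$ is in the stable range.*

*Proof.* Consider $z\,q[E_1]\cdots q[E_j]$ on $P\#Q_1$, with $0<j\le2h$. We may assume that $\deg z=N(k)+4h-2j$. The sections $s_i^{n_G}$ lift the product of the last $j$ classes to a class $\widetilde e_n$ supported on the closed set $J_n\subset\overline M(n)$ of jumping ideal instantons.

If $a_n\in J_n$ converges on both sides, its limit on $Y$ jumps. So $k_Y\ge1$ by Lemma 5.3. By (5.1), its limit in $\mathcal M$ lies in $\overline M_k(X)$.

Suppose that $j<2h$. By Proposition 4.3, Lemma 5.2 applies to $S=\overline M_k(X)$. Then $V\cap J_n$ is empty for large $n$, and the invariant vanishes.

Suppose that $j=2h$. Apply Lemma 5.2 to $S=S_k$. The set $V\cap\overline M_k(X)$ is compact and lies in $M_k^*(X)$. Choose $R$ containing it in its interior. By Lemma A.4(ii),
$$\int_R\widetilde z=D_{X,P}(z).$$
Choose $R'$ containing the zero set of $s$ in its interior.

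A convergent sequence $a_n\in V\cap J_n$ has its limit on $X$ in the interior of $R$, so $k_X=k$ and $k_Y=1$. By Lemma 5.3, its limit on $Y$ lies in the zero set of $s$. Proposition 5.5 now shows that $V\cap J_n\subset\Phi_n(\operatorname{int}O)$ for large $n$. By Lemma A.4(ii), the invariant of the blowup equals
$$\int_O\Phi_n^*\widetilde z\smile\Phi_n^*\widetilde e_n.$$

The maps $\Phi_n:O\to\mathcal M$ converge uniformly to the projection $O\to R$. For large $n$ they avoid the closed sets $B_i$ belonging to $z$, and they send $O|_{\partial R}$ outside $V$. By continuity of Čech cohomology, $\Phi_n^*\widetilde z$ is then the pullback of $\widetilde z\in H^{N(k)}(R,\partial R)$.

Similarly, the sections $\Phi_n^*s_i$ converge to the sections $s_i$ on the fibers of $O$. So $\Phi_n^*\widetilde e_n$ restricts to $(2h)^{-2h}e(s)$ on each fiber $(R',\partial R')$. Integration over the fiber and Proposition 5.4 give $c_GD_{X,P}(z)$.

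For $P\#Q_0$, every limit lies in $\overline M_k(X)$ by (5.1). The same argument, with $R'$ a point and no lines, gives $D_{X,P}(z)$. ∎

*Proof of Theorems 1 and 2.* For an admissible monomial $z$, choose $r$ so that $(k+r,z)$ is in the stable range. Let $E^{(1)},\dots,E^{(r)}$ be the exceptional classes of the $r$-fold blowup, and define
$$D_{X,P}(z)=c_G^{-r}\,D_{X\#r\overline{\mathbb{CP}}^2,\ P\#rQ_1}\big(z\,q[E^{(1)}]^{2h}\cdots q[E^{(r)}]^{2h}\big).$$
By Proposition 5.7, this is independent of $r$ and agrees with Definition 4.4 when that applies. By Proposition 4.5, it defines a linear map on $\mathbb A_G(X)$ which is independent of all choices.

An orientation-preserving diffeomorphism covered by a bundle map can be isotoped to be standard on $r$ balls. It then extends to the blowups, and this gives naturality. The order of the blowups does not affect orientations, because $\widetilde M$ has even dimension. Theorem 2 now follows by applying Proposition 5.7 to the $r$-fold blowup. ∎

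### 5.4 The vanishing theorem

*Proof of Theorem 3.* We may assume that $z=z_1z_2$, where $z_i$ is a monomial on $X_i$, and that $\deg z=N(k)$. Let $N_i$ be the expected dimension function of $X_i$. Let $\kappa_i$ be the largest charge on $X_i$ with $N_i(\kappa_i)<\deg z_i$.

Blowing up $X_i$ and multiplying $z_i$ by $q[E]^{2h}$ raises $\kappa_i$ by one. By Theorem 2, we may therefore assume that $(k,z)$ and both pairs $(\kappa_i,z_i)$ are in the stable range.

Since $b^+(X_i)>0$, we can choose regular pairs on both sides and form a degenerating sequence. Apply Lemma 5.2 on each side, with $S=\overline M_{\kappa_i}(X_i)$. This gives supports $V_1$ and $V_2$ for the classes of $z_1$ and $z_2$.

Suppose that $V_1$ and $V_2$ meet in $\overline M(n)$ for infinitely many $n$. Passing to limits gives charges $k_i>\kappa_i$ with $k_1+k_2\le k$. Then
$$\deg z\le N_1(k_1)+N_2(k_2)\le N(k)-\dim G,$$
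which is a contradiction. So the supports are eventually disjoint, and the product vanishes. ∎

## 6 The K3 surface

All smooth quartics are diffeomorphic by maps preserving $H$, so we may assume that $\operatorname{Pic}X=\mathbb ZH$. Give $X$ the Ricci-flat Kähler metric $g$ in the class $H$.

**Lemma 6.1.** *The pair $(g,0)$ is regular, and $M^*_k$ is nonempty for all large $k$.*

*Proof.* An integral anti-self-dual class lies in $\operatorname{Pic}X$ and is orthogonal to $H$, so it is zero. Thus $g$ is generic. The bundle $\Lambda^+$ is trivial and flat, so the Weitzenböck formula gives
$$\operatorname{coker}d_A^+=H^+(X)\otimes\operatorname{Lie}\Gamma_A.$$
The $\Gamma_A$-invariant part of this space is $H^+(X)\otimes\mathfrak z$, as Definition 3.4 requires.

The Levi-Civita connection on the holomorphic tangent bundle is an instanton with holonomy $SU(2)$. Following [Bal], extend its structure group along a principal homomorphism $SU(2)\to G$. The image has centralizer $Z$ [Ko], so the resulting instanton is irreducible.

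Taubes' construction ([Ta]; see also [DK, §7.2]) grafts a concentrated instanton of charge one onto any instanton with $d_A^+$ surjective. If the background is irreducible, then so is the result, by Proposition 3.8. Induction on the charge finishes the proof. ∎

Write $\mathcal V_A$ for the holomorphic bundle $\operatorname{ad}P\otimes\mathbb C$ defined by an instanton $A$. The manifold $M_k^*$ is complex, with tangent spaces $H^1(X,\mathcal V_A)$ and complex dimension $r=2hk-2\dim G$. The deformation operator is homotopic to a complex linear one over the whole space of connections. Hence the complex orientation agrees with ours up to an overall sign.

*Proof of Theorem 4.* Take $k$ in the stable range, and fix $A_0\in M_k^*$. Choose smooth curves $C_1,\dots,C_r\in|lH|$ in general position, with $l$ large.

*Restriction maps.* For any instanton $A$ of charge at most $k$, the bundle $\mathcal V_A$ is a direct sum of stable bundles with $c_1=0$ and $0\le c_2\le2hk$. Bogomolov's restriction theorem [HL, Theorem 7.3.5] states that a slope-stable bundle remains stable on every smooth curve in $|lH|$, once $l$ exceeds a bound depending only on its rank and discriminant. For large $l$, all the bundles $\mathcal V_A|_{C_i}$ are therefore polystable.

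The moduli space $\mathcal N_i$ of semistable bundles on $C_i$ of rank $\dim G$ and trivial determinant is projective, and its determinant line bundle is ample [DN]. Embed $\mathcal N_i$ in projective space by a power of this bundle. Restriction gives a continuous map
$$\rho_i:\overline M_k\setminus B_i\to\mathcal N_i,$$
which is smooth on each piece and holomorphic on $M_k^*$. On $M^*_k$, it pulls the hyperplane class back to a nonzero multiple of $q(\mathbf P)/H$. By Remark 4.6, we may compute the invariant with these pulled-back classes, up to a nonzero factor.

*Reduction to a count.* Choose generic hyperplanes $\Pi_1,\dots,\Pi_r$. Consider a piece of $S_k$ on which exactly $t$ of the maps $\rho_i$ are defined. It has weight $2(r-t)$, so its dimension is at most $2t-4$ by Proposition 4.3. By Sard's theorem, it contains no point at which all $t$ maps take values in their hyperplanes. Therefore the compact set
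$$\bigcap_i\big(B_i\cup\rho_i^{-1}\Pi_i\big)$$
lies in $M_k^*$. There it is a transverse intersection of complex hypersurfaces, so it is a finite set of points of the same sign. By Lemma A.4(ii), it suffices to show that this set is nonempty for some generic choice.

*Nonemptiness.* For large $l$, Serre vanishing and duality give $H^1(X,\mathcal V_{A_0}(-lH))=0$. The same holds for $A$ in a connected neighborhood $U$ of $A_0$. The map $\operatorname{ad}:\mathfrak g\to\operatorname{End}\mathfrak g$ splits equivariantly, so for $A\in U$ the composite
$$H^1(X,\mathcal V_A)\to H^1(C_i,\mathcal V_A)\to H^1(C_i,\operatorname{End}\mathcal V_A)\tag{6.2}$$
is injective.

We claim that $d\rho_i$ is injective somewhere on $U$. If not, the constant rank theorem gives a smooth path $A_t$ with nonzero velocity in a fiber of $\rho_i$. The bundles $\mathcal V_{A_t}|_{C_i}$ are polystable and define the same point of $\mathcal N_i$, so they are all isomorphic.

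The spaces of homomorphisms from one of these bundles to the others have constant dimension, and so form a smooth vector bundle along the path. Locally, the isomorphisms can therefore be chosen smoothly in $t$. Differentiating shows that the velocity lies in the kernel of (6.2), a contradiction.

Each $d\rho_i$ is thus injective outside a proper analytic subset of $U$. Choose $A\in U$ at which all of them are injective. There are hyperplanes through the points $\rho_i(A)$ whose preimages meet transversely at $A$. This intersection point persists for all nearby hyperplanes, including generic ones. ∎

## Appendix A. Products of partially defined classes

We multiply cohomology classes defined on different open sets by using truncated direct images, as in Deligne's construction of intersection cohomology [GM]. For the standard facts on sheaf cohomology and dimension used below, see [Br2, Ch. II].

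**Definition A.1.** A *marked space* is a compact metrizable space $M$ with closed subsets $B_1,\dots,B_r$ and classes $u_i\in H^{e_i}(M\setminus B_i)$. The *weight* of $x\in M$ is $w(x)=\sum_{i:\,x\in B_i}e_i$. The *size* of a closed set $S$ is
$$\operatorname{size}(S)=\max_{b\ge0}\big(b+\dim\{x\in S:w(x)\ge b\}\big),$$
where $\dim\varnothing=-\infty$.

Suppose that $S$ is a countable union of compact sets, on each of which dimension plus maximal weight is at most $t$. Then $\operatorname{size}(S)\le t$, by the countable sum theorem for covering dimension.

Let $\iota_i$ be the inclusion of $M\setminus B_i$, and set
$$K_i=\tau_{\le e_i}R\iota_{i*}\mathbb Q,\qquad K=K_1\otimes\cdots\otimes K_r.$$
Truncation does not change cohomology in degree $e_i$, with or without supports. So $H^{e_i}(M;K_i)=H^{e_i}(M\setminus B_i)$, and we obtain a *product class*
$$u=u_1\cdots u_r\in H^N(M;K),\qquad N=\sum e_i.$$
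A lift of $u_i$ supported on a relatively closed set $V_i\subset M\setminus B_i$ gives a class on $M$ supported on $B_i\cup V_i$. The product of classes with supports is supported on the intersection of the supports. Away from the $B_i$ we have $K=\mathbb Q$.

**Lemma A.2.** *If $S$ is closed, then $H^j(S;K)=0$ for $j>\operatorname{size}(S)$. If $\operatorname{size}(S)<N$, then $u$ has a lift supported on a closed set disjoint from $S$.*

*Proof.* The stalk of $K$ at $x$ has cohomology in degrees between $0$ and $w(x)$. So the sheaf $\mathcal H^bK$ is supported on the closed set $\{w\ge b\}$. It follows that $H^a(S;\mathcal H^bK)=0$ when $a+b>\operatorname{size}(S)$, and the hypercohomology spectral sequence gives the first claim.

For the second, $H^N(S;K)$ is the direct limit of the groups $H^N(\Omega;K)$ over open neighborhoods $\Omega$ of $S$. Thus $u$ vanishes on some $\Omega$, and it lifts to a class supported on $M\setminus\Omega$. ∎

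**Definition A.3.** Suppose that $S\supset\bigcup B_i$ is closed, that $M\setminus S$ is an oriented $N$-manifold, and that $\operatorname{size}(S)\le N-2$. By Lemma A.2, the map $H^N_c(M\setminus S)\to H^N(M;K)$ is an isomorphism. We define $\langle u_1\cdots u_r,M\rangle$ to be the integral of the compactly supported class corresponding to $u$.

**Lemma A.4.** *The pairing is multilinear and graded-symmetric, and has the following properties.*

*(i) It is unchanged if the $B_i$ are enlarged inside $S$ and the $u_i$ are restricted, provided that $S$ still has size at most $N-2$.*

*(ii) If $u$ has a lift $\widetilde u$ supported on a compact subset of $M\setminus S$, the pairing equals $\int\widetilde u$.*

*(iii) Let $M'\to[0,1]$ be a marked space whose fibers over $0$ and $1$ satisfy Definition A.3. Suppose that $S'\supset\bigcup B_i'$ is closed and has size at most $N-1$. Suppose also that $M'\setminus S'$ is an oriented cobordism between the manifold parts of the two fibers. Then the two pairings agree.*

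*Proof.* The first assertion follows from the corresponding properties of the cup product.

For (i), restriction gives a morphism from the old complex $K$ to the new one. It preserves the product class and is the identity away from $S$.

For (ii), $\widetilde u$ defines an element of $H^N_c(M\setminus S)$ which maps to $u$.

For (iii), Lemma A.2 lifts the product class on $M'$ to a class with compact support in $M'\setminus S'$. The base change morphisms for the $K_i$ show that its restrictions to the two ends lift the product classes there. By (ii), their integrals are the two pairings. These agree by Stokes' theorem. ∎
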